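# Rigorous Renormalization Group Flow Inequalities for the Lattice $\phi^4$ Model in $D=3,4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive exact inequalities for the finite-size renormalization group flow of the lattice $\phi^4$ and Ising models, valid at any coupling. Let $R_L=Z_a/Z_p$ be the ratio of antiperiodic to periodic partition functions. In $D=3$ we prove that $R_L\ge 0.8$ on a single lattice implies $1-R_{2L}\le 4.62\,(1-R_L)^2$ and a finite bulk correlation length. Hence $R_L<0.8$ at the critical point for every $L$, and a critical cluster winds around the lattice with probability above $1/5$. Similar bounds hold in every dimension. They yield pseudocritical couplings that are strict lower bounds on the critical coupling and have shift exponent $1/\nu$. We also construct a neighborhood of the low-temperature fixed point that forces order, bound Binder's parameter at a critical fixed point, and show that in $D=4$ the critical flow has no fixed point with a finite free-energy amplitude.

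PACS numbers: 05.50.+q, 64.60.ae, 75.10.Hk

## I. Introduction

A renormalization group (RG) flow can be drawn by comparing dimensionless observables on lattices of sizes $L$ and $2L$. Itakura [1] did this for the lattice $\phi^4$ model, using Binder's parameter [2] and a second parameter. His Monte Carlo data show a Wilson–Fisher fixed point in $D=3$ and only the Gaussian critical fixed point in $D=4$. With $Z_a/Z_p$ as the second parameter, such comparisons give very precise critical exponents [3].

The method rests on an assumption: a point near the high- or low-temperature corner of the diagram lies in the corresponding phase, and "near" does not depend on $L$. Without this, a critical trajectory could drift into a trivial fixed point beyond the sizes simulated.

Rigorous control of critical periodic lattices is available for the planar Ising model [4], at weak coupling in $D\ge4$ [5], and for the Ising model in $D>4$ [6]. Triviality in $D=4$ has been proved at any coupling in infinite volume [7]. To our knowledge, it has not been shown in $D=3$ that the critical value of $Z_a/Z_p$ stays away from its high-temperature value $1$. Here we prove this with an explicit constant, by deriving a closed inequality for the RG step itself. No simulation, scaling hypothesis or small coupling is used.

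Section II defines the parameters, states the general results and compares them with earlier work. The doubling inequalities are derived in Sec. III and the general results are proved in Sec. IV. Sections V and VI treat $D=3$ and $D=4$. Section VII discusses other models and what remains open.

## II. Modification of the flow-diagram method

We consider the nearest-neighbor Hamiltonian
$$
H=-\gamma\sum_{\langle xy\rangle}s_xs_y+\sum_x\Big(\frac{\alpha}{2}s_x^2+\beta s_x^4\Big),\qquad \gamma,\beta>0, \tag{1}
$$
in $D\ge2$. It differs from that of Ref. [1] by a shift of $\alpha$. The Ising model, which is the limit $\beta=-\alpha/4\to\infty$, is always included. We fix $\alpha,\beta$ and vary $\gamma$.

Let $G(x)$ be the infinite-volume two-point function with free boundary conditions, and let $1/\xi$ be its exponential decay rate along an axis. Then $\xi<\infty$ exactly when $\gamma<\gamma_c$, and there is spontaneous magnetization for $\gamma>\gamma_c$ [8,9]. We write $|x|$ for the maximum norm. The positive constants $c,C$ may change from line to line and never depend on $L$.

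On the periodic lattice of side $L\ge3$ and volume $V=L^D$, let $Z_L$ be the partition function and $G_L$ the two-point function. Put $M=\sum_xs_x$ and $\chi_L=\langle M^2\rangle/V$. Let $Z_L^a$ be the partition function with one direction antiperiodic. Our parameters are
$$
B_L=\frac{\langle M^4\rangle}{\langle M^2\rangle^2},\qquad R_L=\frac{Z_L^a}{Z_L},\qquad Q_L=\frac{Z_{2L}}{(Z_L)^{2^D}} . \tag{2}
$$
The ratio $R_L$ replaces the structure-factor ratio of Ref. [1], where the two are argued to play the same role. The bulk free energy cancels in $Q_L$, leaving the finite-size amplitude of Privman and Fisher [10].

Independent spins give the high-temperature fixed point $(B,R,Q)=(3,1,1)$. Two frozen states give the low-temperature fixed point $(1,0,2^{1-2^D})$. The massless Gaussian model has $R=Q=0$ because of its zero mode.

**Theorem 1.** Let $\bar R_D$ and $K_D$ be given by any applicable column of the following table.

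| | $D=3$ | $D=4$ | any $D\ge2$ |
|---|---|---|---|
| $\bar R_D$ | $0.8$ | $0.9$ | $1-2^{-D}$ |
| $K_D$ | $4.62$ | $7.8$ | $2^{D-1}$ |

Suppose that $R_L\ge\bar R_D$ for one $L\ge3$, so that $\varepsilon\equiv K_D(1-R_L)<1$. Then
$$
1-R_{2L}\le K_D(1-R_L)^2,\qquad \xi\le\frac{2L}{\ln(1/\varepsilon)} . \tag{3}
$$
In particular, $R_L(\gamma_c)<\bar R_D$ for every $L\ge3$.

**Theorem 2.** Fix $R_0\in[\bar R_D,1)$. For $L\ge4$ the equation $R_L(\gamma)=R_0$ has a unique solution $\gamma_L$, and
$$
\gamma_L<\gamma_{2L}<\gamma_c,\qquad \frac{cL}{\ln L}\le\xi(\gamma_L)\le CL . \tag{4}
$$
Thus $\gamma_L\to\gamma_c$. If $\xi=(\gamma_c-\gamma)^{-\nu+o(1)}$, then $\gamma_c-\gamma_L=L^{-1/\nu+o(1)}$.

**Theorem 3.** There is $c_D>0$, depending only on $D$, such that $\gamma>\gamma_c$ whenever $B_L-1<c_DQ_L$ for one $L$ divisible by $4$.

### A. Finite-size criteria in literature

The Simon–Lieb criterion [8] proves exponential decay from one box, but requires correlations of order $L^{1-D}$ at the boundary. The Tomboulis–Yaffe inequality [11] bounds correlations in terms of $1-R_L$, and gives a mass gap if this quantity is known to decay exponentially in $L$. At $\gamma_c$ the two together bound $1-R_L$ from below by an inverse power of $L$. Theorem 1 replaces that power by a constant.

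The closest method is the purity bootstrap of the recent proof of the Haldane gap; see Ref. [12] for accounts and extensions. We borrow its idea that doubling a length squares a small error. Its inputs are purities, that is, inverse Gu–Wen ratios [13], which compare lattices of different shapes. The twist $R_L$ measures only the weight of odd states, and positivity of transfer matrices alone does not turn this into a bound on the even excited states. Our new ingredients are the lower bound in (7), which does so, and the bound (9), which carries the twist to a wider lattice.

Upper bounds on partition functions of covering graphs, and an identity for double covers, appear in Ref. [14]. The two-replica variables and their clusters are those of Ref. [15]. Theorem 3 and Sec. VI use the chessboard method [16].

## III. Doubling inequalities

We work on a periodic box $L_1\times\cdots\times L_D$ with partition function $Z$. Seam $i$ is the set of bonds from $x_i=L_i$ to $x_i=1$. Reversing the couplings on seam $i$ multiplies $Z$ by $R_i$, and reversing them on seams $i$ and $j$ multiplies it by $R_{ij}$. A prime refers to the box with $L_i$ doubled, and we put
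$$P_i=Z'/Z^2 .$$

### A. Cluster representation

Given amplitudes $a_x\ge0$, let $\mathcal Z(a)$ be the Ising partition function with couplings $J_{xy}=\gamma a_xa_y$. Let $r_i(a)$ and $r_{ij}(a)$ be its twist ratios. Expand each bond as
$$e^{\pm J\sigma\sigma'}=e^{J}\,[\,1-p+p\,\delta_{\sigma,\pm\sigma'}],\qquad p=1-e^{-2J}.$$
Under a twist, a configuration of occupied bonds keeps its weight if its constraints are compatible, and has weight zero otherwise.

Hence $r_i$ is the random-cluster probability of the event $E_i$ that no occupied closed path crosses seam $i$ an odd number of times. Likewise $r_{ij}$ is the probability of the event $E_{ij}$ defined with the union of the two seams. These events are decreasing, so $r_i$ decreases in every coupling [17]. On $E_i$ the events $E_j$ and $E_{ij}$ coincide. This observation and the Fortuin–Kasteleyn–Ginibre (FKG) inequality give
$$
|r_j-r_{ij}|\le1-r_i,\qquad r_{ij}\ge r_ir_j . \tag{5}
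$$

The FKG inequality also holds for any density whose logarithm has nonnegative mixed second derivatives [17]. Griffiths' inequalities give $\partial_{a_x}\partial_{a_y}\ln\mathcal Z\ge0$ for $x\neq y$, and $\partial_\gamma\partial_{a_x}\ln\mathcal Z\ge0$. The law of $a=|s|$ in model (1) therefore satisfies FKG and increases stochastically with $\gamma$.

Now $R_i=\langle r_i(|s|)\rangle$. So $1-R_i$ is an odd-winding probability for the embedded clusters used in simulations [3,18], and $R_i$ is nonincreasing in $\gamma$. Two further applications of FKG give
$$
R_{ij}\ge R_iR_j,\qquad \langle s_xs_y\rangle\ge\langle|s_x|\rangle^2\,{\rm Prob}(x\leftrightarrow y)\ge c\,{\rm Prob}(x\leftrightarrow y). \tag{6}
$$
Here $x\leftrightarrow y$ means that the two sites lie in one cluster, and $\langle|s_x|\rangle$ was bounded below by its value at $\gamma=0$.

### B. Two replicas

**Lemma.** For every box and every $j\ne i$,
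$$
R_i\le P_i\le\tfrac12(1+R_i^2), \tag{7}
$$
$$
1-R_i'\le\frac{(1-R_i)^2}{2P_i}, \tag{8}
$$
$$
1-R_j'\le\frac{(1+R_i^2)(1-R_j^2)}{2P_i}. \tag{9}
$$

*Proof.* We take $\beta<\infty$; the Ising case follows by a limit on the fixed box.

The doubled box consists of two copies $s,\tilde s$ of the original box, joined crosswise at seam $i$. Put $t=(s+\tilde s)/\sqrt2$ and $q=(s-\tilde s)/\sqrt2$. An ordinary pair of bonds and a crossed pair become, respectively,
$$
s_xs_y+\tilde s_x\tilde s_y=t_xt_y+q_xq_y,\qquad s_x\tilde s_y+\tilde s_xs_y=t_xt_y-q_xq_y .
$$
Doubling the box is therefore the same as making $q$ alone antiperiodic. The on-site energy becomes
$$
\frac\alpha2(t^2+q^2)+\frac\beta2(t^4+6t^2q^2+q^4), \tag{10}
$$
which depends only on $a=|t|$ and $b=|q|$. Given $a$ and $b$, the signs of $t$ and of $q$ form two independent Ising ferromagnets.

Let $\mathbb E$ be the average over two independent periodic copies, and write $r^t=r(a)$, $r^q=r(b)$. Twisting both copies twists both $t$ and $q$. Summing over the signs, and using the symmetry $t\leftrightarrow q$, we obtain
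$$
\begin{aligned}
R_i^2&=\mathbb E[r_i^tr_i^q], & R_{ij}^2&=\mathbb E[r_{ij}^tr_{ij}^q],\\
P_i&=\mathbb E[r_i^q]=\mathbb E[r_i^t],\qquad & P_iR_j'&=\mathbb E[r_j^tr_{ij}^q]=\mathbb E[r_{ij}^tr_j^q].
\end{aligned} \tag{11}
$$

The upper bound in (7) is the statement $\mathbb E[(1-r_i^t)(1-r_i^q)]\ge0$.

For the lower bound, the density of $(a,b)$ is proportional to $\mathcal Z(a)\mathcal Z(b)$ times the on-site weights. The only factors that couple $a$ to $b$ are $\exp(-3\beta a_x^2b_x^2)$, so the density satisfies the FKG condition in the variables $(a,-b)$. In these variables $r_i^t$ decreases and $r_i^q$ increases. Hence
$$R_i^2=\mathbb E[r_i^tr_i^q]\le\mathbb E[r_i^t]\,\mathbb E[r_i^q]=P_i^2 .$$

Next, (11) gives the identity
$$
\begin{aligned}
&1+R_i^2-R_j^2-R_{ij}^2-2P_i(1-R_j')\\
&\qquad=\mathbb E\big[(1-r_i^t)(1-r_i^q)-(r_j^t-r_{ij}^t)(r_j^q-r_{ij}^q)\big].
\end{aligned}
$$
The right side is nonnegative by (5). Inserting $R_{ij}\ge R_iR_j$ proves (9).

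Finally, the symmetric transfer matrix $T$ in direction $i$ is positive semidefinite and commutes with spin reversal. Let $\rho=T^{L_i}/Z$, and let $\Pi_\pm$ project on even and odd states. Then
$$
{\rm Tr}\,\rho\Pi_-=\tfrac12(1-R_i),\qquad {\rm Tr}\,\rho^2\Pi_-=\tfrac12P_i(1-R_i').
$$
The second trace is at most the square of the first, which is (8). ∎

The lower bound in (7) is an equality for the massive Gaussian model. As a further check, we insert the exact critical partition functions of the planar Ising model [4] for a large square. Then (7), (8) and (9) read $0.373\le0.567\le0.570$, $0.344\le0.347$ and $0.825\le0.865$.

## IV. Detail of the proofs

### A. The RG step

Put $\kappa(y)=(1+y^2)/2y$, which decreases on $(0,1]$. Using $P_i\ge R_i$ in (8) and (9) gives a closed system:
$$
1-R_i'\le\frac{(1-R_i)^2}{2R_i},\qquad 1-R_j'\le\kappa(R_i)(1-R_j^2). \tag{12}
$$

Start from the cube with $R_L\ge\bar R_D$, and double directions $1,\dots,D$ in turn. Define
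$$y_0=\bar R_D,\qquad y_{k+1}=1-\kappa(y_k)(1-y_k^2).$$
As long as these numbers are positive, every undoubled direction has $R_j\ge y_k$ after $k$ doublings.

Now follow direction $1$. The first doubling gives $1-R_1\le(1-R_L)^2/2y_0$. For $k\ge1$, doubling number $k+1$ multiplies $1-R_1$ by at most $2\kappa(y_k)$. The last box is the cube of side $2L$, so
$$
1-R_{2L}\le\Big[\frac{2^{D-2}}{y_0}\prod_{k=1}^{D-1}\kappa(y_k)\Big](1-R_L)^2 . \tag{13}
$$

It remains to evaluate the bracket.

- For $D=3$ and $y_0=0.8$, we have $y_1=0.631$ and $y_2=0.3332\ldots$, and the bracket is $4.617\ldots$.
- For $D=4$ and $y_0=0.9$, we have $y_1=0.8089\ldots$, $y_2=0.6465\ldots$ and $y_3=0.3618\ldots$, and the bracket is $7.78\ldots$.
- For $y_0=1-2^{-D}$, use $\kappa(y)(1+y)\le2$ and $\kappa(y)\le1+(1-y)^2$ on $[\frac12,1]$. These give $1-y_k\le2^{k-D}$ for $k<D$, so the bracket is at most $2^{D-2}\cdot\frac43e^{1/3}<2^{D-1}$.

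This proves the first part of (3). Since $\varepsilon<1$, it gives $R_{2L}\ge R_L$, and the step can be repeated:
$$
K_D(1-R_N)\le\varepsilon^{N/L},\qquad N=2^kL . \tag{14}
$$

### B. The correlation length

Integration by parts gives $\langle s_0\,\partial H/\partial s_0\rangle=1$, and hence
$$4\beta\langle s_0^4\rangle\le1+(|\alpha|+2D\gamma)\langle s_0^2\rangle .$$
So $\langle s_0^4\rangle$ is bounded uniformly in the lattice size and in bounded $\gamma$.

We now argue in the manner of Ref. [11], on the lattice of side $N$. By symmetry take $x_1=|x|=\tau N$ with $0<\tau\le\frac12$. Then
$$G_N(x)={\rm Tr}(\rho^{1-\tau}S\rho^\tau\tilde S),$$
where $S$ and $\tilde S$ multiply by single spins of a layer. Both operators connect only states of opposite parity. With $w=(1-R_N)/2$, the Schwarz inequality gives
$$
{\rm Tr}\,\rho\Pi_+S^2\le\langle s_0^4\rangle^{1/2},\qquad {\rm Tr}\,\rho\Pi_-S^2\le\langle s_0^4\rangle^{1/2}w^{1/2},
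$$
and the same holds for $\tilde S$.

Expand the trace in eigenstates of $\rho$ and use $|S_{kl}\tilde S_{lk}|\le\frac12(|S_{kl}|^2+|\tilde S_{kl}|^2)$. Hölder's inequality with exponents $1/(1-\tau)$ and $1/\tau$, followed by (14), yields
$$
G_N(x)\le\langle s_0^4\rangle^{1/2}\big(w^{\tau/2}+w^{(1-\tau)/2}\big)\le C\varepsilon^{|x|/2L}. \tag{15}
$$
Griffiths' inequality gives $G(x)\le\liminf_NG_N(x)$. This proves the bound on $\xi$ and completes Theorem 1.

### C. The pseudocritical coupling

The function $R_L(\gamma)$ is analytic and nonincreasing, with $R_L(0)=1$ and $R_L(\gamma_c)<R_0$. So $\gamma_L$ exists, is unique, and lies below $\gamma_c$. By (3), $R_{2L}(\gamma_L)>R_0$ and $\xi(\gamma_L)\le CL$. Only the lower bound in (4) remains.

For a box $\Lambda$ containing $x$ but not $y$, the Simon–Lieb inequality [8] states that
$$
G_L(x-y)\le\gamma\sum_{\langle uv\rangle:\,u\in\Lambda,\,v\notin\Lambda}\langle s_xs_u\rangle_\Lambda\,G_L(v-y), \tag{16}
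$$
where $\langle\cdot\rangle_\Lambda$ has free boundary conditions. For $\gamma<\gamma_c$, reflection positivity gives $G(u)\le G(0)e^{-|u|/\xi}$. Take $\Lambda$ centered at $x$ with radius $d-1$, where $d\ge1$ is the periodic distance from $x$ to $y$. With (6) we find
$$
{\rm Prob}(x\leftrightarrow y)\le Cd^{D-1}e^{-(d-1)/\xi}. \tag{17}
$$

A path of odd winding visits both planes $x_1=0$ and $x_1=\lfloor L/2\rfloor$. Summing (17) over pairs of sites in these planes gives
$$
1-R_L\le CL^{3D-3}e^{-(\lfloor L/2\rfloor-1)/\xi}.
$$
At $\gamma_L$ the left side equals $1-R_0$, so $\xi(\gamma_L)\ge cL/\ln L$. This proves Theorem 2.

### D. From one lattice to all larger ones

Let
$$z(n_1,\dots,n_D)=Z(n_1L,\dots,n_DL)/Z_L^{\,n_1\cdots n_D}.$$
As a function of any one argument $n$, it has the form ${\rm Tr}\,W^n$ with $W\ge0$. Applying ${\rm Tr}\,W^n\le({\rm Tr}\,W)^n$ in each direction gives $z\le1$, and in particular $Q_L\le1$.

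Since ${\rm Tr}\,W\le1$, the largest eigenvalue of $W$ is at least ${\rm Tr}\,W^2$. So ${\rm Tr}\,W^n\ge({\rm Tr}\,W^2)^n$. Using this in each direction gives
$$
Z_{nL}\ge(Q_LZ_L)^{n^D}. \tag{18}
$$

Let $L$ be even, add a uniform field $h$, and tile the lattice of side $nL$ by cubes of side $L/2$. Let $A$ be an event in a cube that is invariant under reflections of the cube. Write $Z_N(h;A)$ for the partition function restricted to $A$ in every cube. The chessboard estimate [16] bounds the probability of $A$ in $k$ given cubes by
$$[Z_{nL}(h;A)/Z_{nL}(h)]^{k/(2n)^D}.$$

The restricted transfer matrix across two layers of cubes is an operator times its adjoint. It is therefore positive semidefinite, and $Z_{nL}(h;A)\le Z_L(h;A)^{n^D}$. Also $Z_{nL}(h)\ge Z_{nL}$ by spin reversal symmetry. With (18) we obtain, for all $n$,
$$
{\rm Prob}_{nL,h}(A\text{ in }k\text{ given cubes})\le\Big[\frac{Z_L(h;A)}{Q_LZ_L}\Big]^{k/2^D}. \tag{19}
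$$

### E. The low-temperature fixed point

Set $h=0$. Divide the lattice of side $L$ into $4^D$ blocks of side $L/4$, with average spins $Y_b$, and put $X=M/V$. Translation invariance gives $\langle Y_bX\rangle=\langle X^2\rangle$. The variables $Y_bX$ have nonnegative covariances by Griffiths' inequality, and their sum is $4^DX^2$. Chebyshev's inequality then gives
$$
{\rm Prob}(Y_bX\le0\text{ for some }b)\le\sum_b\frac{{\rm Var}(Y_bX)}{\langle X^2\rangle^2}\le16^D(B_L-1). \tag{20}
$$

Call a cube of $2^D$ blocks *good* if all its $Y_b$ are positive or all are negative, and *bad* otherwise. For the event $A$ that a cube is bad, (20) gives $Z_L(0;A)/Z_L\le16^D(B_L-1)$.

On the lattice of side $nL$, consider the cubes whose corners form a two-dimensional grid of spacing $L/4$. Neighboring cubes share a block, so neighboring good cubes have the same sign. Among any $k$ of these cubes, at least $k/4$ belong to one tiling. Choose
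$$c_D=16^{-D}\,10^{-2^{D+4}}.$$
By (19), if $B_L-1<c_DQ_L$, then any $k$ given cubes are all bad with probability at most $10^{-4k}$.

Suppose two grid points are not joined by a path of good cubes. Then one of them is bad, or is surrounded by a bad circuit, or there is a winding bad circuit; diagonal steps are allowed in circuits. In each case, for some $k\ge1$, a connected set of $k$ bad cubes comes within grid distance $k$ of one of the two points. At most $64^k$ connected sets of size $k$ contain a given point. The probability is therefore at most
$$
2\sum_{k\ge1}(2k+1)^2(0.0064)^k<\tfrac14 .
$$

So $\langle{\rm sgn}\,Y_b\;{\rm sgn}\,Y_{b'}\rangle\ge\frac12$ for blocks arbitrarily far apart as $n\to\infty$. This correlation is at most the probability that a cluster joins the two blocks, and (17) rules this out for $\gamma<\gamma_c$. Thus $\gamma\ge\gamma_c$. The hypothesis is an open condition on $\gamma$, so in fact $\gamma>\gamma_c$. This proves Theorem 3.

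## V. Result for $D=3$

**Theorem 4.** Let $D=3$ and $\gamma=\gamma_c$. For every $L\ge3$,
$$
R_L<0.8,\qquad Q_L<0.46 . \tag{21}
$$
If $(B,Q)$ converges to $(B_*,Q_*)$ along a sequence $L,2L,4L,\dots$, then either $Q_*=0$ or
$$
1+c_3Q_*\le B_*\le3-\frac{3}{8\ln(1/Q_*)} . \tag{22}
$$

By Sec. III A, the first bound says that some critical cluster winds around a prescribed direction with probability greater than $1/5$. This holds on every lattice and for all $\alpha,\beta$. For comparison, the Monte Carlo estimate of the limit is $R_*\approx0.5425$ [3]. Inequality (22) says that a critical fixed point with a finite free-energy amplitude has a non-Gaussian magnetization.

*Proof.* The bound on $R_L$ is Theorem 1. Positivity of the transfer matrices and (7) give $Q_L\le P_1^4<0.82^4<0.46$. The left side of (22) follows from Theorem 3.

For the right side we use the Lee–Yang theorem in the form [19]
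$$
\langle e^{hM}\rangle=e^{\kappa_0h^2}\prod_j\Big(1+\frac{h^2}{\theta_j^2}\Big),\qquad \kappa_0\ge0,\quad\theta_j\text{ real}. \tag{23}
$$
Since $x-x^2/2\le\ln(1+x)\le x$ for $x\geq 0$, on any lattice we have
$$
\frac u2-\frac{3-B}{24}u^2\le\ln\langle e^{hM}\rangle\le\frac u2,\qquad u=h^2\langle M^2\rangle .
$$

The transfer matrices remain positive semidefinite in a field, so $Z_{2L}(h)\le Z_L(h)^{2^D}$. Equivalently,
$$
\ln\langle e^{hM}\rangle_{2L}-2^D\ln\langle e^{hM}\rangle_L\le\ln(1/Q_L).
$$
Use the lower bound on the lattice $2L$ and the upper bound on the lattice $L$. With $u=h^2\langle M^2\rangle_{2L}$, this gives
$$
\frac u2\Big(1-\frac{\chi_L}{\chi_{2L}}\Big)-\frac{3-B_{2L}}{24}u^2\le\ln\frac1{Q_L}.
$$
Maximizing over $u\ge0$, we find that whenever $\chi_{2L}>\chi_L$,
$$
(3-B_{2L})\ln\frac1{Q_L}\ge\frac32\Big(1-\frac{\chi_L}{\chi_{2L}}\Big)^2 . \tag{24}
$$
This inequality holds for all $D$ and $\gamma$.

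At $\gamma_c$ the boundary sum $\gamma\sum\langle s_xs_u\rangle_\Lambda$ in (16) is at least $1$ for every box, since otherwise iteration would give $\xi<\infty$. Summing over boxes of radius at most $L/2-1$ and using Griffiths' inequality gives $\chi_L\ge cL$. Hence $\limsup\chi_{2L}/\chi_L\ge2$ along the doubling sequence, and the right side of (24) has upper limit at least $3/8$. ∎

## VI. Result for $D=4$

In $D=4$, Theorem 1 gives $R_L(\gamma_c)<0.9$. Since $\nu=1/2$ is known [20], Theorem 2 gives $\gamma_c-\gamma_L=L^{-2+o(1)}$ with no further assumption. We can also exclude the alternative $Q_*>0$ left open in Theorem 4.

**Theorem 5.** Let $\gamma=\gamma_c$, with any $\alpha,\beta$. In $D=4$, $Q_L\to0$ as $L\to\infty$. In $D>4$, $Q_L\le CL^{1-D/4}$.

Thus the critical flow runs to the edge $Q=0$, on which the Gaussian fixed point lies. A fixed point with a finite free-energy amplitude, as expected at the Wilson–Fisher point, does not exist in $D=4$.

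*Proof.* We show that the average spin $X$ falls in each of many disjoint intervals with probability at least $cQ_L$.

First let $\gamma_c/2\le\gamma<\gamma_c$. The infinite-volume magnetization $m(h)$ is continuous and increasing, with $m(0)=0$. Let $Y$ be the average spin in a cube of side $L/2$, on the lattice of side $N=nL$ in a field $h>0$.

The infrared bound [16], which holds in a uniform field, bounds the structure factor at $\mathbf k\ne0$ by $[2\gamma\sum_\mu(1-\cos k_\mu)]^{-1}$. Concavity of the magnetization [19] gives ${\rm Var}\,M\le\langle M\rangle/h$, so the zero mode contributes $O(N^{-D})$ to ${\rm Var}\,Y$. Hence, as $n\to\infty$,
$$\langle Y\rangle\to m(h),\qquad \limsup{\rm Var}\,Y\le\Delta^2,\qquad \Delta=CL^{1-D/2}.$$

The event $A=\{|Y-m(h)|\le2\Delta\}$ therefore has probability at least $\frac12$ for large $n$. If $A$ holds in every cube of the lattice of side $L$, then $|X-m(h)|\le2\Delta$. Applying (19) with $k=1$ gives a bound in zero field:
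$$
{\rm Prob}_L\big(|X-m(h)|\le2\Delta\big)\ge2^{-2^D}Q_L\,e^{-hV[m(h)+2\Delta]} . \tag{25}
$$

Fix $h_0>0$ and put $m_0=\min\{m(h_0),1/(h_0V)\}$. For each integer $j\ge1$ with $5j\Delta\le m_0$, choose $h_j\le h_0$ such that $m(h_j)=5j\Delta$. The corresponding intervals in (25) are disjoint, and each exponential factor is at least $e^{-7/5}$. So $\lfloor m_0/5\Delta\rfloor Q_L\le C$. As $Q_L\le1$, it follows that $Q_L\le C\Delta/m_0$.

Now let $\gamma\uparrow\gamma_c$ at fixed $L$, and write $m_c(h)$ for the increasing limit of $m(h)$. We obtain
$$
Q_L(\gamma_c)\le CL^{1-D/2}\max\Big\{\frac1{m_c(h_0)},\,h_0L^D\Big\}\qquad\text{for all }h_0>0. \tag{26}
$$

It remains to bound $m_c$ from below. For $\gamma<\gamma_c$, let $\chi$ be the bulk susceptibility and $U_4$ the connected four-point function, and put
$$\lambda=\chi^{-4}\sum_{x,y,z}|U_4(0,x,y,z)|.$$
Differentiating the logarithm of (23) and passing to infinite volume gives $m(h)\ge\chi h-\lambda\chi^4h^3/6$. Since $\chi$ is continuous and diverges at $\gamma_c$, for any $v>0$ and all small $h$ we can choose $\gamma$ with $\chi=vh^{-2/3}$. Then
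$$
m_c(h)\ge\big(v-\lambda v^4/6\big)h^{1/3}. \tag{27}
$$

In $D>4$ the tree diagram bound [21] gives $\lambda\le C$, so $m_c(h)\ge ch^{1/3}$ for small $h$. Taking $h_0=L^{-3D/4}$ in (26) proves the claim.

In $D=4$ we use the improved tree diagram bound of Ref. [7], namely its Theorem 1.3 and the extension to $\phi^4$ given there. For $\ell\le\xi$, it bounds the contribution to $\lambda$ of quadruples with all mutual distances above $\ell$ by
$$C\Big[\sum_{|x|\le\ell}G(x)^2\Big]^{-c}.$$
In each remaining quadruple, label a close pair $x,y$. The Lebowitz and Griffiths inequalities give
$$|U_4(x,y,z,z')|\le G(x-z)G(y-z')+G(x-z')G(y-z),$$
so these quadruples contribute at most $12(2\ell+1)^4\chi^{-2}$.

The sum $\sum_xG(x)^2$ diverges at $\gamma_c$ in $D=4$ [20]. Letting $\gamma\uparrow\gamma_c$ and then $\ell\to\infty$ shows that $\lambda\to0$. By (27), $m_c(h)/h^{1/3}\to\infty$ as $h\to0$. Taking $h_0=\delta L^{-3}$ in (26) now gives $\limsup_LQ_L\le C\delta$ for every $\delta>0$. ∎

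## VII. Conclusion

Doubling a periodic lattice amounts to twisting the difference of two replicas. This gives a closed inequality for the RG step of $Z_a/Z_p$, and with it a basin of the high-temperature fixed point that does not depend on the lattice size or the bare couplings. The critical trajectory never enters this basin. Fixing $Z_a/Z_p$ inside it gives estimates of $\gamma_c$ that increase under doubling and converge with the bulk exponent.

The argument extends to other one-component models. The quartic form of the potential entered the lemma only in the bound $P_i\ge R_i$, and that proof is unchanged by a positive $s^6$ term. For an arbitrary even single-site weight with finite partition functions, (11) still gives $P_i\ge R_i^2$. Then (13) holds with $\kappa(y)=(1+y^2)/2y^2$ and with $y_0^2$ in the denominator. In $D=3$ this yields (14) with $\bar R_3=0.9$ and $K_3=8$, and also (15) if $\langle s_0^4\rangle$ is bounded. The Blume–Capel model is covered in this way, including its tricritical and first-order transitions.

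Several parts of the numerical picture remain unproved here. We have not shown that the critical flow in $D=3$ converges or that $Q_*>0$, and we obtain no value for $\nu$ or $\omega$ in that dimension. We have not identified the limit of $B_L$ in $D=4$. The constant $c_D$, unlike $\bar R_D$, is far too small for numerical use. Multicomponent and frustrated models need a further idea, because the signs of $t$ and $q$ no longer form independent ferromagnets.

## References

1. M. Itakura, Phys. Rev. E **61**, 5924 (2000); cond-mat/9905215.
2. K. Binder, Z. Phys. B **43**, 119 (1981).
3. M. Hasenbusch, Physica A **197**, 423 (1993); J. Phys. A **32**, 4851 (1999), hep-lat/9902026.
4. A. E. Ferdinand and M. E. Fisher, Phys. Rev. **185**, 832 (1969); P. Di Francesco, H. Saleur, and J.-B. Zuber, Nucl. Phys. B **290**, 527 (1987).
5. J. Park, arXiv:2511.06321.
6. Y. Liu, R. Panis, and G. Slade, arXiv:2405.17353.
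7. M. Aizenman and H. Duminil-Copin, Ann. Math. **194**, 163 (2021); corrigendum, **199**, 479 (2024).
8. B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, *ibid.* **77**, 127 (1980); D. Brydges, J. Fröhlich, and T. Spencer, *ibid.* **83**, 123 (1982).
9. M. Aizenman, D. J. Barsky, and R. Fernández, J. Stat. Phys. **47**, 343 (1987).
10. V. Privman and M. E. Fisher, Phys. Rev. B **30**, 322 (1984).
11. E. T. Tomboulis and L. G. Yaffe, Commun. Math. Phys. **100**, 313 (1985); T. Kanazawa, arXiv:0808.3442.
12. T. Grover, arXiv:2611.07400; S. Lu, arXiv:2611.11049.
13. Z.-C. Gu and X.-G. Wen, Phys. Rev. B **80**, 155131 (2009).
14. N. Ruozzi, in *Advances in Neural Information Processing Systems* **25** (2012); Y. Watanabe, arXiv:2612.02542.
15. J. L. Lebowitz, Commun. Math. Phys. **35**, 87 (1974); L. Chayes, J. Machta, and O. Redner, J. Stat. Phys. **93**, 17 (1998).
16. J. Fröhlich, B. Simon, and T. Spencer, Commun. Math. Phys. **50**, 79 (1976); J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, *ibid.* **62**, 1 (1978).
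17. C. M. Fortuin, P. W. Kasteleyn, and J. Ginibre, Commun. Math. Phys. **22**, 89 (1971); C. J. Preston, *ibid.* **36**, 233 (1974); G. Grimmett, *The Random-Cluster Model* (Springer, Berlin, 2006).
18. R. C. Brower and P. Tamayo, Phys. Rev. Lett. **62**, 1087 (1989).
19. B. Simon and R. B. Griffiths, Commun. Math. Phys. **33**, 145 (1973); C. M. Newman, *ibid.* **41**, 1 (1975).
20. H. Duminil-Copin and R. Panis, arXiv:2404.05700.
21. M. Aizenman, Commun. Math. Phys. **86**, 1 (1982); J. Fröhlich, Nucl. Phys. B **200**, 281 (1982).
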